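# A HARTOGS THEOREM FOR VERTEX ALGEBRAS

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** We show in this note that a simple quasi-lisse vertex algebra can be recovered from its localization away from the deep singularities of its associated variety.

Throughout, $V=\oplus_{\Delta\in\frac12\mathbb Z_{\ge0}}V_\Delta$ is a purely even vertex operator algebra over $\mathbb C$ with $V_0=\mathbb C\mathbf 1$. We assume that it is finitely strongly generated and has a nondegenerate invariant bilinear form; in particular it is simple. Let $R=V/C_2(V)$, and let $X=\operatorname{Specm}R$ be the associated variety, which is a Poisson cone. We make one geometric assumption.

**(S)** *$X$ is irreducible of dimension $n>0$, it has finitely many symplectic leaves, and its normalization has symplectic singularities in the sense of* [B].

For example, (S) holds for the simple affine algebras of non-integral admissible level whose variety is a nonzero nilpotent orbit closure, cf. [A2], [P]. Denote by $O$ the open leaf.

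Inverting elements of $R$ produces a sheaf $\mathcal V$ on the conical open subsets of $X$, the **microlocalization** of $V$, with $\Gamma(X;\mathcal V)=V$; see 1.3. Our main results are the following.

**Theorem A.** *The sheaf $\mathcal V$ is simple over $O$: for a nonempty principal conical open set $X_g\subset O$, the only closed ideals of $\mathcal V(X_g)$ are $0$ and $\mathcal V(X_g)$.*

**Theorem B.** *Let $Z\subset X$ be a closed conical subset of codimension at least $3$. Every section of $\mathcal V$ over $X-Z$ agrees on $O-Z$ with a unique element of $V$. In particular, if $X-O$ has codimension at least $4$, then*
$$V=\Gamma(O;\mathcal V).$$

The last formula applies, for instance, to the algebras of types $D_4,E_6,E_7,E_8$ and level $-h^\vee/6-1$, for which $O$ is the minimal nilpotent orbit [AM].

The question whether $V$ can be rebuilt from generic points of $X$ underlies the free field realizations of Beem, Meneghelli and Rastelli [BMR], where $X$ is a Higgs branch. Descriptions by global sections are known for explicit families: critical level $W$-algebras [AKMa], Hilbert schemes [AKMo], and hypertoric varieties [AFM]. The closest result is that of Arakawa, Dai and Song [ADS], who identify a class of BRST reductions with global chiral differential operators on a smooth quotient. All these arguments start from a presentation of the algebra. Theorem B needs none. Theorem A is the counterpart, at the open leaf and for an arbitrary $V$ satisfying (S), of the simplicity of Drinfeld–Sokolov reductions predicted in [KRW].

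**0.2.** Both theorems are proved by analytic continuation along certain rational curves. A *line* is a section of the fibration over $\mathbb P^1$ associated with the cone $X$, see 2.3. The vertex algebra forces such curves to exist.

**Theorem C.** *Two general points of $X$ are joined by a line. If $X-O$ has codimension at least $4$, every line joining them lies in $O$ and has normal bundle $\mathcal O(1)^n$.*

Thus they are twistor lines in the sense of [HKLR].

The idea is as follows. A point of $X$ is a linear functional on $V$. Pairing two such functionals by the invariant form gives a power series in a parameter $t$. At $t=0$ this series sees the weight grading of $V$. At $t=\infty$ its correlation functions are concentrated on the lines joining the two points, and sections of $\mathcal V$ can be inserted in them. A finiteness theorem, 3.6, lets us pass from one end to the other.

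Two restrictions remain. We assume (S) and do not deduce it from finiteness of the number of leaves. Also, we do not remove the leaves of codimension $2$ in Theorem B; Remark 2.6 explains the obstacle.

**0.3.** The notation and the sheaf $\mathcal V$ are set up in §1. In §2, which is pure geometry, we study lines. In §3 we prove the finiteness theorem and Theorem C. The continuation along lines is done in §4. Theorems A and B, with two applications, are deduced in §5.

**0.4.** Localization of vertex algebras at zero modes goes back to [MSV], and its microlocal form to [AKMa]. The pairing of Whittaker vectors is Gaiotto's [G]. Correlation functions at a point of $X$ were recently used by Dong, Gao, Ren and Zhu [DGRZ] to study Zhu's algebra. Bounding coinvariants by a filtration is Zhu's method [Z]. For associative algebras, the analogous theory is due to Losev [Lo]; his finite generation arguments are not used here.

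## §1. Recollections on vertex algebras

**1.1.** We write $Y(v,z)=\sum_j v[j]z^{-j}$, that is, $v[j]=v_{(j-1)}$. For $v\in V_\Delta$, the operator $v[j]$ shifts weights by $\Delta-j$. Let $\partial=L_{-1}$. We have
$$(v[0]w)[l]=\sum_{j\le0}v[j]\,w[l-j]+\sum_{j\ge1}w[l-j]\,v[j],\tag{1.1}$$
$$(\partial v)[j]=(1-j)\,v[j-1],\qquad v[l]w\equiv(-1)^l\,w[l]v \pmod{\partial V}.\tag{1.2}$$

Put $\mathrm i=\sqrt{-1}$ and $v^\dagger[l]=\sum_{m\ge0}(L_1^mv)[l-m]/m!$. The invariant form, normalized by $(\mathbf 1,\mathbf 1)=1$, satisfies
$$(v[j]w,w')=\mathrm i^{2\Delta}\,(w,v^\dagger[2\Delta-j]w')\qquad(v\in V_\Delta).\tag{1.3}$$
Its existence gives $L_1V_1=0$, whence $V=\ker L_1\oplus\partial V$. So every homogeneous element of $R$ has a quasi-primary lift. We fix quasi-primary strong generators $a^1,\dots,a^r$ of positive weight.

**1.2.** Let $V=F^0\supset F^1\supset\cdots$ be Li's filtration [Li], [A1]. The space $F^p$ is spanned by the vectors $a^{\alpha_1}[-n_1]\cdots a^{\alpha_m}[-n_m]\mathbf 1$ with $n_i\ge0$ and $\sum n_i\ge p$. We have $R=V/F^1$, and $\operatorname{gr}V$ is generated by $R$ as a differential algebra. Each $\operatorname{gr}^pV$ is a finitely generated $R$-module. For $v\in F^p$,
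$$v[j]F^q\subset F^{p+q-j},\qquad\text{and}\qquad v[j]F^q\subset F^{p+q-j+1}\ \text{ if }j\ge1.$$
The operations $v[0]w$ and $v[1]w$ induce the product and the Poisson bracket of $R$. We regard elements of $V$ as functions on $X$. The group $\mathbb C^*$ acts on $X$ by $f(s\cdot x)=s^{2\Delta}f(x)$ for $f\in R_\Delta$.

Let $\mathcal U\subset\operatorname{End}V$ be the algebra generated by all modes. Let $\mathcal U_m$ be spanned by the products $v^1[j_1]\cdots v^l[j_l]$ with $v^i\in F^{q_i}$ and $\sum(j_i-q_i)\le m$. The commutator formula gives
$$\mathcal U_mF^q\subset F^{q-m},\qquad[\mathcal U_m,\mathcal U_{m'}]\subset\mathcal U_{m+m'-1}.\tag{1.4}$$
We will often use the following identity, valid in any ring:
$$D\xi^N=\sum_{m\ge0}\binom Nm\xi^{N-m}D_m,\qquad D_0=D,\quad D_{m+1}=[D_m,\xi].\tag{1.5}$$

**1.3. Microlocalization.** Let $\mathcal A_k\subset\operatorname{End}(V/F^k)$ be generated by the operators $v[0]$. Let $g\in V$ be homogeneous, and put $X_g=\{g\ne0\}$. By (1.4), $\operatorname{ad}g[0]$ is nilpotent on $\mathcal A_k$, so the powers of $g[0]$ form an Ore set. Put
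$$\mathcal V_k(X_g)=(V/F^k)\big[g[0]^{-1}\big].$$
This $\mathcal A_k$-module has the usual universal property. It has a finite filtration with factors $(\operatorname{gr}^pV)_g$, $p<k$. If $h$ is invertible on $X_g$, then $h[0]$ is invertible on these factors, hence on the module. So the module depends only on $X_g$. Since the factors form sheaves, we get a sheaf $\mathcal V_k$, graded by weight, on the conical open subsets of $X$. Set
$$\mathcal V(U)=\oplus_\Delta\varprojlim_k\mathcal V_k(U)_\Delta .$$
Formula (1.5) with $\xi=g[0]$ and $N<0$ extends all modes of $V$ to $\mathcal V(X_g)$.

By a **closed ideal** of $\mathcal V(X_g)$ we mean a graded subspace which is closed in the $F$-topology and stable under all modes and under $g[0]^{-1}$. The map $V\to\mathcal V(X_g)$ is injective for $X_g\neq\emptyset$, because its kernel is a proper ideal of $V$.

The same construction applies to any graded vertex algebra $W$ with a graded homomorphism $V\to W$. We denote the resulting sheaf on $X$ by $\mathcal W$.

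**1.4. Lemma.** *If $X_g\subset O$, a nonzero element of $(\operatorname{gr}^pV)_g$ has a nonzero germ at every point of $X_g$.*

The elements of $\operatorname{gr}^pV$ whose support differs from $X$ form a submodule $K$. The operator $v[1]$ acts on $\operatorname{gr}^pV$ as a derivation over $\{v,\cdot\}$, so it preserves $K$. Hence the annihilator of $K$ is a Poisson ideal. The support of $K$ is then a union of leaves different from $X$, and it does not meet $O$. △

## §2. Lines on a symplectic cone

**2.1.** Let $\omega$ be the symplectic form of $O$, and let $E$ be the Euler field, $Ef=\Delta f$ for $f\in R_\Delta$. Put $\theta=\iota_E\omega$. The bracket has weight $-1$, so $d\theta=\omega$. Since $\theta(E)=0$, the pull-back of $\theta$ under the action map $\mathbb C^*\times O\to O$ is $s^2\theta$.

Let $\nu:\tilde X\to X$ be the normalization. By (S), $\theta$ is a reflexive form on $\tilde X$, and $\tilde X$ has canonical singularities [B]. We use the following theorem of Kebekus ([Ke], Theorem 5.2).

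*Reflexive forms on varieties with klt singularities can be pulled back along arbitrary morphisms of such varieties. The pull-back is compatible with composition, and it is the usual one where the morphism takes values in the smooth locus.*

So any morphism $\varphi$ from a smooth variety to $\tilde X$ gives a regular form $\varphi^*\theta$, even if its image consists of singular points.

**2.2. Lemma.** *The form $\varphi^*\theta$ depends only on $\nu\varphi$.*

After shrinking the source we may assume that $\nu\varphi$ takes values in a leaf $S$. The Hamiltonian fields $\xi_f$, $f\in R$, lift to $\tilde X$ [Se]. They are tangent to $S'=\nu^{-1}(S)_{\rm red}$ and span the tangent spaces of $S$. Hence $S'$ is smooth and étale over $S$. Let $\theta'$ be the pull-back of $\theta$ to $S'$. It suffices to show that $\theta'$ comes from $S$.

Choose a resolution $\pi:X'\to\tilde X$ to which all vector fields lift ([GKK], Corollary 4.7). With a suitable sign convention, $\theta(\xi_f)=Ef$ on $O$, and hence on $X'$. Restrict this equality to a component of $\pi^{-1}(S')$ which dominates a given component of $S'$. The fields $\xi_f$ are tangent to it, so by functoriality $\theta'(\xi_f)=Ef$ on $S'$. This determines $\theta'$ in terms of $S$. △

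**2.3.** A **line from $x$ to $y$** is a morphism $\gamma:\mathbb A^1\to X$ such that, for every $f\in R_\Delta$, the polynomial $f(\gamma(u))$ has degree at most $2\Delta$, constant term $f(x)$, and coefficient $f(y)$ at $u^{2\Delta}$. Equivalently, $\gamma(0)=x$, and $s\cdot\gamma(1/s)$ extends to $s=0$ with value $y$. Lines are the sections of $(X\times(\mathbb C^2-0))/\mathbb C^*\to\mathbb P^1$.

A **broken line** is a pair of morphisms $\gamma_1,\gamma_2:\mathbb A^1\to X$ with $\deg f(\gamma_i(u))\le\Delta$ for $f\in R_\Delta$, such that the points
$$c_i=\lim_{s\to0}s\cdot\gamma_i(s^{-2})$$
satisfy $c_1=\mathrm i\cdot c_2$. Its ends are $\gamma_1(0)$ and $\gamma_2(0)$. It is *trivial* if both maps are constant.

Lines and broken lines are parametrized by affine varieties.

**2.4. Proposition.** *For $(x,y)$ in a dense open subset of $O\times O$, every broken line with ends $x,y$ is trivial.*

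Consider a family of broken lines over a smooth irreducible variety $T$, such that the end map $(x,y):T\to O\times O$ is a submersion. By constructibility and generic smoothness, it is enough to show that such a family is trivial.

The map $\gamma_1:T\times\mathbb A^1\to X$ lifts to $\tilde X$, and so does $s\cdot\gamma_1(s^{-2})$. Write
$$\gamma_1^*\theta=\alpha(u)+\kappa(u)\,du,$$
where $\alpha$ and $\kappa$ are polynomials in $u$ with coefficients in $\Omega^1(T)$ and $\mathcal O(T)$. The pull-back of $\theta$ under $s\cdot\gamma_1(s^{-2})$ is
$$s^2\alpha(s^{-2})-2s^{-1}\kappa(s^{-2})\,ds.$$
It is regular at $s=0$ and restricts there to $c_1^*\theta$. Therefore $\kappa=0$ and
$$\gamma_1^*\theta=x^*\theta+u\eta,\qquad\eta=c_1^*\theta .$$
The same argument and Lemma 2.2 give $\gamma_2^*\theta=y^*\theta-u\eta$.

For a tangent vector $\zeta$ to $T$ we have, at $u=0$,
$$\eta(\zeta)=(d\gamma_1^*\theta)(\partial_u,\zeta)=\omega(\partial_u\gamma_1,dx(\zeta)).$$
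So $\eta$ vanishes on $\ker dx$. Likewise it vanishes on $\ker dy$. These two kernels span the tangent space of $T$, hence $\eta=0$. Thus $\partial_u$ lies in the kernel of $\gamma_i^*\omega$. Near $u=0$ the map $\gamma_i$ is a submersion into $O$, so $\partial_u\gamma_i=0$. △

**2.5. Proposition.** *Let $Z\subset X$ be closed and conical, of codimension at least $3$. For $(x,y)$ in a dense open subset of $O\times O$, every line from $x$ to $y$ misses $Z$. If such a line lies in $O$, its normal bundle is $\mathcal O(1)^n$.*

Again it suffices to treat a family $\gamma:T\times\mathbb A^1\to X$ with submersive end map. Regularity of the pull-back of $\theta$ under $\gamma$ and under $s\cdot\gamma(1/s)$ gives
$$\gamma^*\theta=x^*\theta+u\eta+u^2y^*\theta+\kappa\,du,$$
with $\eta$ and $\kappa$ independent of $u$.

Fix a point of $T$, with tangent space $\mathsf T$. On $\mathsf T$ consider the alternating forms
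$$\omega(u)=x^*\omega+u\,d\eta+u^2y^*\omega.$$
Together they give a form on $\mathsf T\otimes\mathcal O_{\mathbb P^1}$ with values in $\mathcal O(2)$. Its rank is at most $n$, and it equals $n$ at $0$ and $\infty$. Let $\mathcal E$ be the quotient of $\mathsf T\otimes\mathcal O$ by the kernel of this form. It is a bundle of rank $n$ with a generically nondegenerate $\mathcal O(2)$-valued form. So $\deg\mathcal E\le n$, with equality only if the form is nondegenerate everywhere.

The fibres of $\mathcal E$ at $0$ and $\infty$ are $T_xO$ and $T_yO$, and $\mathsf T$ maps onto their direct sum. So every summand of $\mathcal E$ has degree at least $1$. It follows that $\mathcal E=\mathcal O(1)^n$ and that $\omega(u)$ has rank $n$ for all $u$. If the line lies in $O$, the derivative of the evaluation map identifies $\mathcal E$ with its normal bundle.

Suppose that all lines of the family meet $Z$ at finite values of $u$. Then some divisor $D\subset T\times\mathbb A^1$ is mapped into $Z$. The form $d\gamma^*\theta$ has rank at least $n$ at every point. So its restriction to the smooth part of $D$ has rank at least $n-2$. By functoriality, this restriction is generically a pull-back from a variety of dimension at most $n-3$. This is a contradiction. △

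**2.6. Remark.** Leaves of codimension $2$ need not be avoided. Let $X=\{ab=c^N\}$, with $c$ of weight $1$ and $a,b$ of weight $N/2$. Consider the lines for which $c,a,b$ are proportional to
$$(u-\alpha)(u-\beta),\qquad(u-\alpha)^j(u-\beta)^{N-j},\qquad(u-\alpha)^{N-j}(u-\beta)^j.$$
They pass through the origin if $0<j<N$. For $j\ne N/2$ they join general pairs of points.

**2.7.** Fix $Z$ as in 2.5, possibly empty. Call a pair $x,y\in O-Z$ **good** if $(x,y)$ satisfies 2.4 and $(x,\mathrm i\cdot y)$ satisfies 2.5. The good pairs contain a dense open subset of $O\times O$.

## §3. Whittaker functionals and sewing

**3.1.** The full dual $V^*$ is a right $\mathcal U$-module, by $(\psi D)(v)=\psi(Dv)$. For $x\in X$, let $N_x\subset V^*$ consist of the functionals $\psi$ which vanish on some $F^{k_0}$ and are killed by a power of each $a^\alpha[0]-a^\alpha(x)$. Evaluation at $x$ is such a functional; we denote it by $\phi_x$.

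Fix $\psi\in N_x$, and put $M=\psi\,\mathcal U$, $M_p=\psi\,\mathcal U_p$. By (1.4), $M_p=0$ for $p\le-k_0$. Also by (1.4), $A=\operatorname{gr}M$ is a quotient of the commutative ring $\operatorname{gr}\mathcal U$. Let $v_j\in A$ be the image of $v[j]\in\mathcal U_j$.

**3.2. Lemma.** (a) *The map $v\mapsto\sum_jv_ju^j$ is a ring homomorphism $R\to A((u))$. The elements $a^\alpha_j$, $j>-k_0$, generate $A$.*

(b) *The elements $v_j$ for $j<0$, and $v_0-v(x)$, are nilpotent.*

(c) *Each $M_p$ is finite-dimensional, and $M\subset N_x$.*

If $v\in F^1$, then $v[j]\in\mathcal U_{j-1}$, so $v_j=0$. When (1.1) is applied to $\psi$, only finitely many terms survive. This gives the homomorphism. The assertion on generators follows from (1.1), (1.2) and the spanning set of $F^p$.

The elements of negative degree are nilpotent because the grading of $A$ is bounded below. The elements $a_0^\alpha-a^\alpha(x)$ are nilpotent by the definition of $N_x$. Now (b) follows from (a).

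By (a) and (b), the graded pieces of $A$ are finite-dimensional. An element of $M_p$ kills $F^{k_0+p}$. A power of $v[0]-v(x)$ maps $M_p$ into $M_{p-1}$ for all $p$. This proves (c). △

In particular, a closed point of $\operatorname{Spec}A$ is an arc in $X$ starting at $x$.

**3.3.** Let $g\in V$ be homogeneous, with $b=g(x)\ne0$. The subspaces
$$V(k,N)=F^k+(g[0]-b)^NV$$
define a topology on $V$, which we call the $x$-topology. By (1.4) and (1.5), all modes are continuous in it. Since $b\neq0$, we have
$$V/V(k,N)=\mathcal V_k(X_g)\big/(g[0]-b)^N\mathcal V_k(X_g).$$
So $\mathcal V(X_g)$ maps to the completion of $V$, compatibly with the modes. Every continuous map from $V$ to a discrete vector space therefore extends to $\mathcal V(X_g)$. By 3.2 this applies to every $\psi\in N_x$.

**Lemma.** *For $\psi\in N_x$ and $l\in\mathbb Z$, the map $V\to M_l$, $v\mapsto\psi\,v[l]$, is continuous in the $x$-topology.*

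It kills $F^{l+k_0}$. Put $h=g-b\mathbf 1$. By (1.1), $\psi\,(h[0]^Nv)[l]$ is a sum of terms
$$\psi\;h[j_1]\cdots h[j_m]\;v[l']\;h[j'_1]\cdots h[j'_{N-m}],$$
with $j_i\le0$, $j_i'\ge1$, and total index $l$. The elements $h_j$, $j\le0$, generate a nilpotent ideal of $A$. Hence $\psi\,h[j_1]\cdots h[j_m]=0$ once $m\ge N_0$, for some $N_0$ depending only on $\psi$ and $h$. If instead $N-m\ge l+k_0$, then $\psi\,h[j_1]\cdots h[j_m]v[l']$ lies in $M_{-k_0}=0$. So all terms vanish when $N\ge N_0+l+k_0$. △

Thus $\psi(\sigma)\in\mathbb C$ and $\psi\,\sigma[l]\in M_l$ are defined for $\sigma\in\mathcal V(X_g)$. Moreover $(\psi\,\sigma[0])(\mathbf 1)=\psi(\sigma)$.

**3.4. Lemma.** *Let $x\in X_g\subset O$ and $\sigma\in\mathcal V(X_g)$. If $\psi(\sigma)=0$ for all $\psi\in N_x$, then $\sigma=0$.*

Suppose that $\sigma$ has a nonzero symbol in $(\operatorname{gr}^pV)_g$. Write $\sigma\equiv g[0]^{-m}v$ modulo $F^{p+1}$, with $v\in F^p$. By 1.4 and Krull's theorem, $v\notin\mathfrak m_x^N\operatorname{gr}^pV$ for some $N$.

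On $L=V/F^{p+1}$, the operators $a^\alpha[0]-a^\alpha(x)$ generate a finite-dimensional nilpotent Lie algebra $\mathfrak n$, and $L$ is a finitely generated $U(\mathfrak n)$-module. The augmentation ideal $\mathfrak m\subset U(\mathfrak n)$ has the Artin–Rees property [Mc]. That is, for large $N'$,
$$\mathfrak m^{N'}L\cap\operatorname{gr}^pV\subset\mathfrak m^N\operatorname{gr}^pV=\mathfrak m_x^N\operatorname{gr}^pV.$$
Choose a functional $\psi$ on $L/\mathfrak m^{N'}L$ with $\psi(v)\ne0$. Then $\psi\,g[0]^m$ belongs to $N_x$ and does not vanish on $\sigma$. △

**3.5. Sewing.** For $\chi\in V^*$, define $\chi_\Delta\in V_\Delta$ by $\chi(w)=(\chi_\Delta,w)$ for $w\in V_\Delta$. Put
$$\Phi(\psi,\chi)=\sum_\Delta t^{2\Delta}\psi(\chi_\Delta)\in\mathbb C[[t]],\qquad\hbar=t^{-1}.$$
The constant term of $\Phi(\psi,\chi)$ is $\psi(\mathbf 1)\chi(\mathbf 1)$. By (1.3), for $v\in V_\Delta$,
$$\hbar^j\,\Phi(\psi\,v[j],\chi)=\mathrm i^{2\Delta}\,\hbar^{2\Delta-j}\,\Phi(\psi,\chi\,v^\dagger[2\Delta-j]).\tag{3.1}$$

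From now on $(x,y)$ is a good pair and $\psi\in N_x$. Let $M,A$ be as in 3.1, and let $M',A'$ be the same objects for $\phi_y$. Give $M\otimes M'$ the tensor product filtration, and form its Rees module
$$\mathcal C=\oplus_d\,\hbar^d(M\otimes M')_d,\qquad\mathcal C/\hbar\mathcal C=A\otimes A'.$$
Extend $\Phi$ to a $\mathbb C[\hbar]$-linear map $\mathcal C\to\mathbb C((t))$, and let $\Lambda$ be its image.

For $D\in\mathcal U_m$, the operators $\hbar^mD\otimes1$ and $1\otimes\hbar^mD$ act on $\mathcal C$. For a quasi-primary $g$ of weight $\Delta$, put
$$r_{g,j}=\hbar^jg[j]\otimes1-\mathrm i^{2\Delta}\,\big(1\otimes\hbar^{2\Delta-j}g[2\Delta-j]\big).$$
By (3.1), $\Phi\circ r_{g,j}=0$. Let $B$ be the quotient of $A\otimes A'$ by the reductions of all the $r_{g,j}$ modulo $\hbar$. Then $\Lambda/\hbar\Lambda$ is a quotient of $B$. By 3.2, the closed points of $\operatorname{Spec}B$ are lines from $x$ to $\mathrm i\cdot y$. Denote this set of lines by $\Sigma$.

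**3.6. Theorem.** *The algebra $B$ is finite-dimensional, and $\Lambda$ is a free $\mathbb C[\hbar]$-module of finite rank.*

Let $I\subset A\otimes A'$ be generated by the components of top degree of the reductions of the $r_{a,j}$, where $a$ runs over the generators. If $a$ has weight $\Delta$, these components are, up to nonzero factors,
$$a_j\otimes1\ \ (j>\Delta),\qquad1\otimes a_j\ \ (j>\Delta),\qquad a_\Delta\otimes1-\mathrm i^{2\Delta}(1\otimes a_\Delta).$$
The last one occurs only for integral $\Delta$.

By 3.2, $(A\otimes A')/I$ is finitely generated, and its closed points are broken lines with ends $x,y$. Since the pair is good, there is at most one such point. So $(A\otimes A')/I$ is finite-dimensional, and therefore so is $B$.

In particular, $I$ contains all of $A\otimes A'$ in degrees above some $d_0$. Let $d>d_0$ and $m\in(M\otimes M')_d$. Express the symbol of $m$ through the generators of $I$, and subtract the corresponding elements of $\sum r_{a,j}\mathcal C$ from $\hbar^dm$. The result lies in $\sum_{e<d}\mathbb C[\hbar]\,\hbar^e(M\otimes M')_e$, and it has the same image under $\Phi$.

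By induction, $\Lambda$ is generated by the images of the spaces $\hbar^e(M\otimes M')_e$ with $e\le d_0$. Their sum is finite-dimensional. Finally, $\Lambda\subset\mathbb C((t))$ has no torsion. △

**3.7.** Take $\psi=\phi_x$. Then $\Phi(\phi_x,\phi_y)=1+O(t)$, so $\Lambda\ne0$. By 3.6, $\Lambda/\hbar\Lambda\ne0$. Hence $B\ne0$, and there is a line from $x$ to $\mathrm i\cdot y$. Together with 2.5, this proves Theorem C. △

## §4. Continuation along a line

We keep the notation of 3.5, and put $\Lambda_k=\Lambda/\hbar^k\Lambda$. These spaces are finite-dimensional, and $\bigcap_k\hbar^k\Lambda=0$ by 3.6.

**4.1.** For $v\in V$, define the correlation function
$$\lambda(v)=\sum_ju^j\hbar^j\,\Phi(\psi\,v[j],\phi_y).\tag{4.1}$$
For $v\in V_\Delta$, formula (3.1) gives
$$\lambda'(v):=(\mathrm iu)^{-2\Delta}\lambda(v)=\sum_{l\ge0}u^{-l}\hbar^l\,\Phi(\psi,\phi_y\,v^\dagger[l]).\tag{4.2}$$
We extend $\lambda'$ linearly to $V$. Thus $\lambda(v)$ is a Laurent polynomial, and
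$$\lambda(V)\subset u^{-k_0}\Lambda[u],\qquad\lambda'(V)\subset\Lambda[u^{-1}].\tag{4.3}$$
If $v\in F^k$, then $v[j]\in\mathcal U_{j-k}$, so $\lambda(v)\in\hbar^k\Lambda[u^{\pm1}]$. We obtain $\mathbb C[u^{\pm1}]$-linear maps
$$\lambda_k:(V/F^k)[u^{\pm1}]\longrightarrow\Lambda_k[u^{\pm1}].$$

The next statement says that $\lambda_k$ is concentrated on the lines of $\Sigma$. For a quasi-primary $g$, put
$$\Pi_g(\xi)=\prod_{\gamma\in\Sigma}\big(\xi-g(\gamma(u))\big)\in\mathbb C[u][\xi].$$

**4.2. Proposition.** *For every $k$ there is an $N$ such that*
$$\lambda_k\big(w\,\Pi_g(g[0])^N\,v\big)=0\qquad\text{for all }w\in\mathcal A_k,\ v\in V/F^k.$$

By (1.4) and (1.5), it is enough to treat $w=1$.

Put $\mathcal C_u=\mathcal C[u^{\pm1}]$ and $\mathcal R=\sum r_{h,j}\mathcal C_u$, the sum being over all quasi-primary $h$ and all $j$. Then $\Phi(\mathcal R)=0$. For $c\in\mathcal C_u$, put
$$\langle c\,|\,v\rangle=\sum_ju^j\,\Phi\big((\hbar^jv[j]\otimes1)c\big).$$
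The sum is finite by (3.1), and $\lambda(v)=\langle\psi\otimes\phi_y\,|\,v\rangle$. Let $\Delta$ be the weight of $g$. Formulas (1.1) and (3.1) give $\langle c\,|\,g[0]v\rangle=\langle Gc\,|\,v\rangle$, where
$$G=\sum_{j\le0}u^j\,\hbar^jg[j]\otimes1+\mathrm i^{2\Delta}\sum_{j\ge1}u^j\,\big(1\otimes\hbar^{2\Delta-j}g[2\Delta-j]\big).$$
These sums are finite on each vector.

Let $\mathcal D$ be the algebra of operators on $\mathcal C_u$ which agree, on each finite set of vectors, with a polynomial in $u^{\pm1}$, $\hbar$ and the operators $\hbar^mD\otimes1$, $1\otimes\hbar^mD$ for $D\in\mathcal U_m$. By (1.4), $[\mathcal D,\mathcal D]\subset\hbar\mathcal D$. Put $P=\Pi_g(G)\in\mathcal D$.

On $\mathcal C_u/(\mathcal R+\hbar\mathcal C_u)=B[u^{\pm1}]$, the operator $G$ is multiplication by an element whose value at $\gamma\in\Sigma$ is $g(\gamma(u))$. So $P$ is nilpotent there. This is the case $k=1$ of the following claim: for some $N_k$,
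$$P^{N_k}\mathcal C_u\subset\mathcal R+\hbar^k\mathcal C_u.\tag{4.4}$$

Assume (4.4) for $k$, and let $N\ge N_k+k$. For $r=r_{h,j}$, formula (1.5) gives
$$P^Nr=rP^N-\sum_{m\ge1}\binom NmP^{N-m}r_m,\qquad r_m\in\hbar^m\mathcal D.$$
By (4.4), the terms with $1\le m\le k$ map $\mathcal C_u$ into $\mathcal R+\hbar^{k+1}\mathcal C_u$. The terms with $m>k$ do so trivially. Hence $P^N\mathcal R\subset\mathcal R+\hbar^{k+1}\mathcal C_u$, and
$$P^{N+N_1}\mathcal C_u\subset P^N\mathcal R+\hbar P^N\mathcal C_u\subset\mathcal R+\hbar^{k+1}\mathcal C_u .$$
This proves (4.4) for all $k$.

Applying (1.5) once more, we get $DP^N\mathcal C_u\subset\mathcal R+\hbar^k\mathcal C_u$ for every $D\in\mathcal D$ and $N\ge N_k+k$. Take $D=\hbar^jv[j]\otimes1$ and sum over $j$. We obtain
$$\lambda\big(\Pi_g(g[0])^Nv\big)=\langle P^N(\psi\otimes\phi_y)\,|\,v\rangle\in\hbar^k\Lambda[u^{\pm1}].\qquad△$$

**4.3.** Let $Q$ be the quotient of $(V/F^k)[u^{\pm1}]$ by the largest $\mathcal A_k[u^{\pm1}]$-submodule contained in $\ker\lambda_k$. By 4.2, $\Pi_g(g[0])$ is nilpotent on $Q$.

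Suppose that $g$ does not vanish identically on any line of $\Sigma$. Then $g[0]$ is invertible on $Q[\Pi_g(0)^{-1}]$. By the universal property in 1.3, $\lambda_k$ extends to
$$\lambda_k:\mathcal V_k(X_g)\longrightarrow\Lambda_k\otimes\mathbb C[u^{\pm1},\Pi_g(0)^{-1}]\subset\Lambda_k\otimes\mathbb C(u).$$
By uniqueness in the universal property, these extensions are compatible with restriction to smaller sets of the same kind.

Consequently, if $U$ is a conical open set containing $x$, each $\sigma\in\mathcal V(U)$ defines a rational function $\lambda_k(\sigma)$. It is regular at every $u_0\in\mathbb C^*$ such that all the points $\gamma(u_0)$, $\gamma\in\Sigma$, lie in $U$. Indeed, graded prime avoidance provides a set $X_g\subset U$ containing these finitely many points.

**4.4. Proposition.** *Let $g$ be quasi-primary with $g(x)g(y)\ne0$, and let $\sigma\in\mathcal V(X_g)$ have weight $\Delta$. The Laurent expansions of $\lambda_k(\sigma)$ at $u=0$ and at $u=\infty$ are the reductions modulo $\hbar^k\Lambda$ of*
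$$\sum_ju^j\hbar^j\,\Phi(\psi\,\sigma[j],\phi_y)\qquad\text{and}\qquad(\mathrm iu)^{2\Delta}\sum_{l\ge0}u^{-l}\hbar^l\,\Phi(\psi,\phi_y\,\sigma^\dagger[l]).$$
*Both series have coefficients in $\Lambda$.*

Here $\psi\,\sigma[j]$ is defined by 3.3 at the point $x$. Similarly,
$$\phi_y\,\sigma^\dagger[l]=\sum_{m\le l}\phi_y\,(L_1^m\sigma)[l-m]/m!$$
is defined by 3.3 at the point $y$.

Choose $k'\ge k$ large, and write $\sigma\equiv g[0]^{-m}v$ modulo $F^{k'}$, with $v$ homogeneous. Let $N$ be as in 4.2. By construction,
$$\lambda_k(\sigma)=\lambda_k(\rho(g[0])v),$$
where $\rho(\xi)$ is the inverse of $\xi^m$ modulo $\Pi_g^N$.

All roots of $\Pi_g$ tend to $b=g(x)$ as $u\to0$. So $\xi-b$ is $u$-adically topologically nilpotent in $\mathbb C[[u]][\xi]/(\Pi_g^N)$. Let $q\in\mathbb C[\xi]$ be an inverse of $\xi^m$ modulo $(\xi-b)^{N'}$. As $N'\to\infty$, $q$ tends to $\rho$ in this ring. By (4.3), any given coefficient of the expansion of $\lambda_k(\sigma)$ at $0$ equals that of $\lambda_k(q(g[0])v)$ for large $N'$.

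The vector $q(g[0])v\in V$ agrees with $\sigma$ modulo $V(k',N')$. So for large $k'$ and $N'$, Lemma 3.3 identifies the coefficient of $u^j$ in $\lambda(q(g[0])v)$ with $\hbar^j\Phi(\psi\,\sigma[j],\phi_y)$. This proves the assertions at $0$.

At infinity we repeat the argument with $\lambda'$. Let $\Delta_g$ be the weight of $g$, and put
$$\Pi'_g(\xi)=\prod_{\gamma\in\Sigma}\big(\xi-(\mathrm iu)^{-2\Delta_g}g(\gamma(u))\big).$$
By homogeneity, $\lambda'$ kills $\Pi'_g(g[0])^NV$ modulo $\hbar^k$. Moreover $(\mathrm iu)^{-2\Delta}\lambda_k(\sigma)$ is the reduction of $\lambda'(\rho'(g[0])v)$, where $\rho'$ is the inverse of $\xi^m$ modulo $\Pi_g'^{\,N}$. The lines of $\Sigma$ end at $\mathrm i\cdot y$, so the roots of $\Pi_g'$ tend to $g(y)$ as $u\to\infty$. Finally, $v\mapsto\phi_y\,v^\dagger[l]$ is continuous in the $y$-topology, by 3.3 and the continuity of the mode $L_1$. The preceding argument, with (4.2) in place of (4.1), gives the second expansion. △

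## §5. Simplicity and extension of sections

**5.1.** Let us prove Theorem A. Choose $g$ quasi-primary, and let $J\subset\mathcal V(X_g)$ be a closed ideal. Its image in $R_g$ is a Poisson ideal. Since $X_g$ is connected and symplectic, the zero set of this ideal is either empty or all of $X_g$.

In the first case, $J$ contains an element with symbol $1$. Applying to it the operators $a^\alpha[-j]$ and $g[0]^{-1}$, we obtain all of $(\operatorname{gr}V)_g$ as symbols. Since $J$ is closed, $J=\mathcal V(X_g)$.

In the second case, choose a good pair $x,y\in X_g$. Then $\phi_y(J)=0$. Let $\sigma\in J$ be homogeneous, and let $w\in V$. We have $\phi_y(\partial V)=0$, so (1.2) and continuity give
$$(\phi_y\,\sigma[l])(w)=(-1)^l\phi_y(w[l]\sigma)=0.$$
The same holds for $L_1^m\sigma\in J$. Hence $\phi_y\,\sigma^\dagger[l]=0$ for all $l$.

Let $\psi\in N_x$. By 4.4, the rational function $\lambda_k(\sigma)$ has zero expansion at infinity, so it is zero. Its expansion at $0$ then shows that $\Phi(\psi\,\sigma[0],\phi_y)\in\hbar^k\Lambda$. This holds for every $k$, so $\Phi(\psi\,\sigma[0],\phi_y)=0$. The constant term of this series in $t$ is $\psi(\sigma)$. Thus $\psi(\sigma)=0$ for all $\psi\in N_x$, and $\sigma=0$ by 3.4. △

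**5.2.** Let us prove Theorem B. Let $\sigma\in\mathcal V(X-Z)$ have weight $\Delta$. Choose a good pair $(x,y)$, and a quasi-primary $g$ with $x,y\in X_g\subset O-Z$. Let $\psi\in N_x$.

The lines of $\Sigma$ miss $Z$. By 4.3, $\lambda_k(\sigma)$ is regular on $\mathbb C^*$, so it is a Laurent polynomial. Its two expansions in 4.4 therefore coincide. Compare the coefficients of $u^0$ for all $k$. We get an exact equality in $\mathbb C((t))$:
$$\Phi(\psi\,\sigma[0],\phi_y)=\mathrm i^{2\Delta}\,t^{-2\Delta}\,\Phi(\psi,\phi_y\,\sigma^\dagger[2\Delta]).\tag{5.1}$$
If $\Delta<0$, the right side is zero.

Suppose that $\psi$ vanishes on $V_{\le\Delta}$. Then $\Phi(\psi,\chi)$ is divisible by $t^{2\Delta+1}$ for every $\chi$. So the right side of (5.1) has no constant term, and $\psi(\sigma)=0$.

Thus the linear form $\psi\mapsto\psi(\sigma)$ factors through the restriction map from $N_x$ to the finite-dimensional space $(V_{\le\Delta})^*$. Hence there is a $v\in V_{\le\Delta}$ with $\psi(\sigma)=\psi(v)$ for all $\psi\in N_x$. By 3.4, $\sigma=v$ on $X_g$. Applying 1.4 to the symbol of $\sigma-v$, we get $\sigma=v$ on all of $O-Z$. Uniqueness of $v$ was noted in 1.3. For the last assertion of the theorem, take $Z=X-O$. △

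**5.3.** The applications rest on one observation. Let $V\to W$ be a graded homomorphism of vertex algebras, and let $X_g\subset O$. Suppose that $R_g\to(W/C_2(W))_g$ is surjective, with nonzero target. Then
$$\mathcal V(X_g)\xrightarrow{\ \sim\ }\mathcal W(X_g).\tag{5.2}$$
Indeed, $\operatorname{gr}W$ is generated by $W/C_2(W)$ as a differential algebra. So the map is surjective on symbols, and hence surjective by completeness. Its kernel is a proper closed ideal, which is zero by Theorem A.

**5.4. Corollary.** *Suppose that $X-O$ has codimension at least $4$. Let $W\supset V$ be a simple graded vertex algebra. If the morphism $\operatorname{Spec}W/C_2(W)\to\operatorname{Spec}R$ is a closed embedding over $O$ and its image meets $O$, then $W=V$.*

The image in $O$ is a nonempty closed Poisson subvariety, so it is all of $O$. By (5.2) and Theorem B, $\Gamma(O;\mathcal W)=V$. The map $W\to\Gamma(O;\mathcal W)$ is injective because $W$ is simple. △

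**5.5. Corollary.** *Let $\mathcal D^{ch}$ be a sheaf of chiral differential operators* [MSV], [GMS] *on a smooth irreducible variety $Y$. Suppose that $Y$ has an affine cover $\{Y_\alpha\}$ such that the algebras of sections over the $Y_\alpha$ and their intersections carry compatible $\frac12\mathbb Z$-gradings. Let $V\to\Gamma(Y;\mathcal D^{ch})$ be a graded homomorphism, and let $\mu:T^*Y\to X$ be the induced map. Suppose that $\mu$ is an isomorphism over $X-Z$, where $Z\supset X-O$ is closed and conical of codimension at least $3$. Then $V$ is the span of the homogeneous global sections of $\mathcal D^{ch}$.*

For $W=\mathcal D^{ch}(Y_\alpha)$, the algebra $\operatorname{gr}W$ is the ring of functions on the arc space of $T^*Y_\alpha$. It is a domain, and Li's filtration of $W$ is separated. Cover $X-Z$ by sets $X_g$ such that $\mu^{-1}(X_g)$ lies in some $T^*Y_\alpha$. By (5.2), a homogeneous global section of $\mathcal D^{ch}$ defines a section of $\mathcal V$ over $X-Z$. By Theorem B it agrees there with an element of $V$. The map $W\to\mathcal W(X_g)$ is injective, so the two sections of $\mathcal D^{ch}$ agree on $Y_\alpha$, and hence on $Y$. △

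## References

[A1] T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, *Math. Z.* **270** (2012).

[A2] T. Arakawa, Associated varieties of modules over Kac–Moody algebras and $C_2$-cofiniteness of $W$-algebras, *Int. Math. Res. Not.* (2015), no. 22.

[ADS] T. Arakawa, X. Dai, B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

[AFM] T. Arakawa, A. E. V. Ferrari, S. Möller, Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories, arXiv:2606.24708.

[AKMa] T. Arakawa, T. Kuwabara, F. Malikov, Localization of affine $W$-algebras, *Comm. Math. Phys.* **335** (2015).

[AKMo] T. Arakawa, T. Kuwabara, S. Möller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, arXiv:2309.17308.

[AM] T. Arakawa, A. Moreau, Joseph ideals and lisse minimal $W$-algebras, *J. Inst. Math. Jussieu* **17** (2018).

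[B] A. Beauville, Symplectic singularities, *Invent. Math.* **139** (2000).

[BMR] C. Beem, C. Meneghelli, L. Rastelli, Free field realizations from the Higgs branch, *JHEP* **09** (2019), 058.

[DGRZ] C. Dong, X. Gao, L. Ren, Y. Zhu, Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.

[G] D. Gaiotto, Asymptotically free $\mathcal N=2$ theories and irregular conformal blocks, arXiv:0908.0307.

[GKK] D. Greb, S. Kebekus, S. Kovács, Extension theorems for differential forms and Bogomolov–Sommese vanishing on log canonical varieties, *Compos. Math.* **146** (2010).

[GMS] V. Gorbounov, F. Malikov, V. Schechtman, Gerbes of chiral differential operators. II, *Invent. Math.* **155** (2004).

[HKLR] N. Hitchin, A. Karlhede, U. Lindström, M. Roček, Hyperkähler metrics and supersymmetry, *Comm. Math. Phys.* **108** (1987).

[Ke] S. Kebekus, Pull-back morphisms for reflexive differential forms, *Adv. Math.* **245** (2013).

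[KRW] V. Kac, S.-S. Roan, M. Wakimoto, Quantum reduction for affine superalgebras, *Comm. Math. Phys.* **241** (2003).

[Li] H. Li, Abelianizing vertex algebras, *Comm. Math. Phys.* **259** (2005).

[Lo] I. Losev, Finite-dimensional representations of $W$-algebras, *Duke Math. J.* **159** (2011).

[Mc] J. C. McConnell, The intersection theorem for a class of non-commutative rings, *Proc. London Math. Soc.* **17** (1967).

[MSV] F. Malikov, V. Schechtman, A. Vaintrob, Chiral de Rham complex, *Comm. Math. Phys.* **204** (1999).

[P] D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent orbits, *Funct. Anal. Appl.* **25** (1991).

[Se] A. Seidenberg, Derivations and integral closure, *Pacific J. Math.* **16** (1966).

[Z] Y. Zhu, Modular invariance of characters of vertex operator algebras, *J. Amer. Math. Soc.* **9** (1996).
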